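\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Remark*}{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\bk}{\bar k}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\alt}{\mathcal A}
\newcommand{\sym}{\mathcal S}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Finiteness Results for Hilbert's Irreducibility Theorem in Several Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

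\begin{abstract}
Let $f(t_1,\dots,t_r,X)$ be a polynomial over a number field $k$ with
Galois group $\alt_n$ or $\sym_n$. We prove that there is a constant
$c$, depending only on $r$, such that the resolvent variety of every
subgroup which contains no $\alt_{n-c}$ dominates a variety of general
type. Hence the Galois group still contains $\alt_{n-c}$ after any
dominant rational substitution for the parameters. Granting the
Bombieri--Lang conjecture, a proof of which has recently been
announced, the same holds for all specializations in $k^r$ outside a
proper Zariski closed set.

For $r=1$, results of this kind are due to M\"uller,
Guralnick--Shareshian, Neftin--Zieve and Monderer--Neftin, and rest on
genus computations. We replace these by a construction of differential
tensors from auxiliary functions, which works in every dimension and
needs no assumption on the ramification.
\end{abstract}

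\section{Introduction}

Let $k$ be a number field, $t=(t_1,\dots,t_r)$ a tuple of variables,
and $f(t,X)\in k(t)[X]$ an irreducible polynomial. By Hilbert's
irreducibility theorem, the specializations $t\mapsto\bar t\in k^r$
which change the Galois group of $f$ form a thin set. Thin sets can be
Zariski dense. One would like to know which factorizations, and which
Galois groups, occur for a dense set of $\bar t$. For $r=1$ this asks
what happens infinitely often.

We study the typical case that the Galois group is $\alt_n$ or
$\sym_n$. For one parameter it is well understood. M\"uller \cite{Mu}
showed that if the group is doubly transitive and the curve $f=0$ has
genus at least $2$, then $f(\bar t,X)$ is reducible for only finitely
many $\bar t\in k$. Guralnick and Shareshian \cite{GS}, and Neftin and
Zieve \cite{NZ}, determined for large $n$ the maximal subgroups whose
fixed fields can have genus at most $1$. From this, Monderer and Neftin
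\cite{MN} deduced that for large $n$ the specialized group contains
$\alt_{n-2}$ for all but finitely many $\bar t$. Kadets and Neftin
\cite{KN} treat algebraic values of a single parameter. At the other
extreme, Ben-Porath \cite{BP} applies a uniform version of
Bombieri--Lang to the generic polynomial, where $r=n$.

Here we treat every polynomial with group $\alt_n$ or $\sym_n$, in any
number of parameters. Our main result, Theorem \ref{T:main}, gives a
constant $c=c(r)$ with the following property. \emph{If a subgroup of
the geometric Galois group contains no conjugate of $\alt_{n-c}$, then
its fixed field contains the function field of a variety of general
type.} The constant does not depend on $n$, on the degree of $f$ in
$t$, or on the singularities of the branch locus. It has to be at least
$r$.

The arithmetic consequence uses the Bombieri--Lang conjecture in its
weak form.
\begin{itemize}
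\item[(BL)] On a positive dimensional variety of general type over a
number field, the rational points are not Zariski dense.
\end{itemize}
Proofs of (BL) were announced in December 2026, see \cite[\S1.4]{Tu}
for the announcement of Alp\"oge, and \cite{OAI}. We have not checked
them, and keep (BL) as an explicit hypothesis wherever it is used. It
yields that \emph{the Galois group of $f(\bar t,X)$ contains
$\alt_{n-c}$ for all $\bar t\in k^r$ outside a proper Zariski closed
set.} If $f$ has degree $n$, then these specializations have an
irreducible factor of degree at least $n-c$.

Two further consequences are unconditional. The same conclusions hold
for $f(g(z),X)$, whenever $z\mapsto g(z)$ is a dominant rational map.
And if an indecomposable generically finite map between rationally
connected $r$-folds has monodromy group $\alt_n$ or $\sym_n$ with $n$
large, then the action is the one on $m$-sets for some $m\le c$.

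The results for one parameter use that the genus of a fixed field can
be read off from the permutation character and the branch cycles. No
such formula is available for the Kodaira dimension. A pluricanonical
form acquires poles when it is pushed down to a quotient, both along
the ramification divisors and at the singularities. The loss need not
be small, since the stabilizer of a set of size $n/2$ contains about
half of all transpositions.

Our proof has three steps. In Section \ref{S:tensors} a fixed point
theorem provides differential tensors on the field generated by
boundedly many roots. In Section \ref{S:aux} we construct further
tensors, whose zeros cancel the poles which the first ones acquire on a
quotient. They are leading terms of an auxiliary function on the square
of the Galois closure. This reduces the problem to a combinatorial
condition on a permutation group. We verify the condition for
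intransitive groups in Section \ref{S:app}, and this suffices for the
results about factorizations. Only Section \ref{S:class}, which treats
the remaining groups, uses the classification of the finite simple
groups.

The passage from Hilbert sets to fixed fields follows Fried \cite{Fr}
and M\"uller \cite{Mu}. Fields of ordered and of unordered sets of
roots are also compared in \cite{NZ} and \cite{KN}. The auxiliary
function is modeled on the Thue--Siegel method. We conclude general
type from a theorem of Campana and P\u aun \cite{CP}.

\section{Galois Theoretic Preparation}

A function field over an algebraically closed field is \emph{of general
type} if it has positive transcendence degree, and a smooth projective
model with big canonical divisor. By a \emph{regular form} of a
function field we mean a regular differential form on such a model.
Groups act from the left.

\subsection{Hilbert sets and fixed fields}

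Let $k$ be a field of characteristic $0$, and $f(t,X)\in k(t)[X]$ be
separable with Galois group $A$ over $k(t)$. Galois groups of
specializations are regarded as subgroups of $A$, up to conjugacy. Let
$L$ be a splitting field of $f$ over $\bk(t)$, and
$G=\Gal(L/\bk(t))\trianglelefteq A$. Call $U\le G$ \emph{admissible} if
the fixed field $L^U$ contains no field of general type over $\bk$.

\begin{Proposition}\label{P:Hset}\leavevmode
\begin{itemize}
\item[(a)] If $g_1,\dots,g_r\in k(z)=k(z_1,\dots,z_m)$ are
algebraically independent, then $\Gal(f(g(z),X)/k(z))$ contains an
admissible group.
\item[(b)] If $k$ is a number field and {\rm(BL)} holds, then
$\Gal(f(\bar t,X)/k)$ contains an admissible group for all
$\bar t\in k^r$ outside a proper Zariski closed set.
\end{itemize}
\end{Proposition}

\begin{proof}
Enlarging $k$ can only shrink the groups in question. In (a), let $U$
be the Galois group over $\bk(z)$. Then $L^U$ embeds into $\bk(z)$, so
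none of its subfields is of general type.

In (b) we pass to a finite extension of $k$. We may then assume that
$L$ comes from an \'etale $G$-cover $\tilde V\to V$ over $k$, with $V$
open in affine space. We may also assume that for each inadmissible $U$
there is a dominant rational map over $k$ from $\tilde V/U$ to a
variety of general type. By (BL), the $k$-points of these finitely many
varieties $\tilde V/U$ map into a proper closed subset of $V$. After
shrinking $V$, the group $\Gal(f(\bar t,X)/k)$ is the decomposition
group $U$ of a point above $\bar t\in V(k)$. The image of this point in
$\tilde V/U$ is rational, which gives (b).
\end{proof}

Suppose that $A$ is $\alt_n$ or $\sym_n$ with $n\ge5$. If $G=1$, then
the splitting field of $f$ over $k(t)$ is a constant field extension.
In this case the group in (a) is $A$, and so is the group in (b) for
$\bar t$ in a dense open set. Otherwise $G$ is $\alt_n$ or $\sym_n$,
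and this is the case we have to study.

\subsection{Removing superfluous parameters}\label{SS:min}

Let $C$ be an algebraically closed field of characteristic $0$. Let $F$
be a function field over $C$ without nonzero regular forms of positive
degree, for instance the function field of a rationally connected
variety. Let $L/F$ be Galois with group $G=\alt_n$ or $\sym_n$.

Among the $G$-stable fields between $C$ and $L$ on which $G$ acts
faithfully, choose $L_0$ of least transcendence degree. Then $L_0^G$
inherits the assumption on $F$, and $L_0^U\subseteq L^U$ for all $U$.
So it suffices to find fields of general type in $L_0$. Except in the
corollaries, we therefore make the following assumptions from now on.
\begin{itemize}
\item $L$ has transcendence degree $r\ge1$ over $C$, and so does every
$G$-stable field between $C$ and $L$ on which $G$ acts faithfully.
\item $n$ is sufficiently large in terms of $r$.
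\end{itemize}
\emph{Bounded} will mean bounded in terms of $r$ alone. The pointwise
stabilizer in $G$ of $J\subseteq\{1,\dots,n\}$ is denoted by $G_J$.

\section{Differential Tensors}\label{S:tensors}

\subsection{Orders at valuations}

A \emph{valuation} is a divisorial valuation $w$ of $L/C$, normalized
to have value group $\mathbb Z$. Its ring is $\cO_w$. A \emph{divisor}
is a $\mathbb Q$-divisor on a smooth projective model of $L$,
identified with its pullbacks to higher models. Divisors on models of
the fields $L^U$ are pulled back to $L$. So $w(D)$ is defined for all
$w$, and we set
\[
\cL(D)=\{u\in L\mid w(u)\ge-w(D)\text{ for all }w\}.
\]
The \emph{pole divisor} $M$ of $u_1,\dots,u_m\in L$ is given by
\[
w(M)=\max(0,-w(u_1),\dots,-w(u_m)).
\]
It is the pullback of a hyperplane under $(1:u_1:\dots:u_m)$. So it is
nef, and it is big if the $u_i$ include a transcendence basis.

Let $U\le G$, and let $\Lambda_w^U$ be the $\cO_w$-submodule of
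$\Omega=\Omega_{L/C}$ generated by the $dy$ with $y\in\cO_w\cap L^U$.
Choose $y_1,\dots,y_r\in\cO_w\cap L^U$ such that $y_1$ is a uniformizer
of this ring, and $y_2,\dots,y_r$ map to a transcendence basis of its
residue field. We call them \emph{local coordinates} for $(w,U)$. Their
differentials form a basis of $\Lambda_w^U$.

A \emph{tensor of weight $m$} is a nonzero element
$\xi\in\Omega^{\otimes m}$. Let $\ord_w^U\xi$ be the least value of $w$
on the coefficients of $\xi$ with respect to a basis of
$(\Lambda_w^U)^{\otimes m}$. This order is additive for tensor
products.

\begin{Definition}
For a divisor $D$, let $\lambda_U(D)\in[0,\infty]$ be the infimum of
the ratios $m/s$, where $s$ is a positive integer and some tensor $\xi$
of weight $m$ satisfies $\ord_w^U\xi\ge s\,w(D)$ for all $w$.
\end{Definition}

\begin{Lemma}\label{L:lambda}
Let $V\le U\le G$.
\begin{itemize}
\item[(a)] $\lambda_U$ is subadditive, and homogeneous for positive
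rational scalars. If $D-D'$ is effective or big, then
$\lambda_U(D')\le\lambda_U(D)$.
\item[(b)] $\lambda_V(D)\le\lambda_U(D)$, and
$\lambda_{gUg^{-1}}(gD)=\lambda_U(D)$ for $g\in G$.
\item[(c)] If $I$ is the inertia group of $w$ in $U$, and $\xi$ has
weight $m$, then $\ord_w^U\xi\ge\ord_w^V\xi-m\abs{I\setminus V}$.
\item[(d)] Let $H$ be the pole divisor of a transcendence basis of $F$.
If $\lambda_U(H)<\infty$, then $L^U$ is of general type.
\end{itemize}
\end{Lemma}

\begin{proof}
For (a), take tensor products, and multiply a tensor power of $\xi$ by
a section of the corresponding multiple of $D-D'$. Part (b) follows
from $\Lambda_w^U\subseteq\Lambda_w^V$ and transport of structure.

Local coordinates for $(w,1)$ arise from those for $(w,U)$ on replacing
$y_1$ by a uniformizer of $\cO_w$. Since $w(y_1)=\abs I$, the module
$\Lambda_w^1/\Lambda_w^U$ has length $\abs I-1$. Hence
$\Lambda_w^V/\Lambda_w^U$ has length $\abs I-\abs{I\cap V}$, and (c)
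follows.

In (d), let $\xi$ have weight $m$ and $\ord_w^U\xi\ge w(H)$ for all
$w$. The product of the $u\xi$, $u\in U$, in the symmetric algebra of
$\Omega^{\otimes m}$ is nonzero and $U$-invariant. On a smooth
projective model $Y$ of $L^U$ on which $H$ is defined, it gives a
nonzero map $\cO_Y(H)\to(\Omega_Y^1)^{\otimes m\abs U}$. Here $H$ is
big, and in particular $m>0$. By the theorem of Campana and P\u aun
(\cite{CP}, see also \cite{Sch}), a smooth projective variety is of
general type if a tensor power of its cotangent bundle contains a big
line bundle.
\end{proof}

\subsection{Sums of conjugate divisors}

The next lemma bounds the sum of all conjugates of a divisor by a
multiple of the sum of only $r$ of them.

\begin{Lemma}\label{L:average}
Let $N$ be a nef and big divisor which is fixed by $G_J$, and set
$\hat N=\sum_{g\in G/G_J}gN$. Then there is $J'$ with
$\abs{J'}\le r\abs J$ and
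\[
\lambda_{G_{J'}}(\hat N)\le r3^rn^{\abs J}\lambda_{G_J}(N).
\]
\end{Lemma}

\begin{proof}
Let $\bar N=\hat N/[G:G_J]$. The intersection numbers
$g_1N\cdots g_rN$ have average $\bar N^r>0$. Choose the $g_i$ such that
this number is at least $\bar N^r$, and set $D=\sum_ig_iN$. Then
$D^r\ge r!\,\bar N^r$.

As $\bar N$ is $G$-invariant, we have $D\cdot\bar N^{r-1}=r\bar N^r$.
The sequence $D^j\cdot\bar N^{r-j}$ is logarithmically concave by the
Khovanskii--Teissier inequalities \cite[\S1.6]{Laz}. So
$D^{r-1}\cdot\bar N\le r^{r-1}\bar N^r$, and $r!>(r/3)^r$ gives
\[
D^r>r\,D^{r-1}\cdot3^{-r}\bar N.
\]
By Siu's criterion \cite[Theorem 2.2.15]{Laz}, this inequality between
nef divisors implies that $D-3^{-r}\bar N$ is big. Now take
$J'=\bigcup_ig_iJ$, and use Lemma \ref{L:lambda}(a),(b) together with
$[G:G_J]\le n^{\abs J}$.
\end{proof}

\subsection{Fields generated by few roots}

The assumption on $F$ and the minimality of $L$ enter only through the
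following lemma.

\begin{Lemma}\label{L:start}
There are a constant $a_0=a_0(r)$, a transcendence basis
$x_1,\dots,x_r$ of $F$ with pole divisor $H$, and a nonempty set $J$,
such that $\abs J\le a_0$ and $\lambda_{G_J}(H)\le n^{a_0}$.
\end{Lemma}

\begin{proof}
We first find a regular form, by an argument as in \cite{Xu}. Let $p$
be the least prime above $r+1$, and $\abs{J_0}=p(r+1)$. The group
$E\cong(\mathbb Z/p)^{r+1}$ generated by disjoint $p$-cycles on $J_0$
acts faithfully on $L^{G_{J_0}}$, hence on a smooth projective model
$Y$ of this field. Haution \cite[Theorem 1.2.1]{Ha} proved that a
$p$-group acting on a projective variety of dimension less than $p-1$
has a fixed point if $p\nmid\chi(\cO)$. But $E$ has no fixed point,
since it cannot act faithfully on a tangent space of dimension $r$. So
$\chi(\cO_Y)\ne1$. By Hodge symmetry, $Y$ has a regular $i$-form
$\omega\ne0$ for some $i\ge1$.

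Let $W$ be the $C$-span of the $G$-conjugates of $\omega$. Since
$G=\alt_nG_{J_0}$, the trace $\sum_{g\in\alt_n}g\omega$ is
$G$-invariant. So it is a regular form of $F$, hence zero. The same
then holds for each conjugate of $\omega$, so $\alt_n$ has no nonzero
fixed vector in $W$. As $n$ is large, every nonzero $\alt_n$-quotient
of $W$ has dimension greater than $2^r$.

Let $\rho$ be the dimension of the $L$-span of $W$, so
$1\le\rho\le2^r$. Map a general point of a model of $L$ to the space of
those forms in $W$ which vanish there. This is a $G$-equivariant
rational map to the Grassmannian of subspaces of codimension $\rho$, on
which $\alt_n$ has no fixed point. So $G$ acts faithfully on the
function field of the image, and this field has transcendence degree
$r$. It is generated by the ratios of the Pl\"ucker coordinates
\[
g_1\omega\wedge\dots\wedge g_\rho\omega\in
\textstyle\bigwedge^\rho(\bigwedge^i\Omega)\subseteq
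\Omega^{\otimes i\rho}.
\]
Choose $\eta_0,\dots,\eta_r$ among these tensors such that the
functions $u_j=\eta_j/\eta_0$, $1\le j\le r$, are algebraically
independent. Let $M$ be their pole divisor.

At most $(r+1)2^r$ conjugates $g\omega$ are involved. Let $J_1$ be the
union of the corresponding sets $gJ_0$; its size is bounded. The $u_j$
are fixed by $G_{J_1}$, and $\ord_w^{G_{J_1}}\eta_j\ge0$ for all $j$
and $w$. Thus $\ord_w^{G_{J_1}}\eta_0\ge w(M)$, and
$\lambda_{G_{J_1}}(M)\le r2^r$.

The coefficients of the polynomials $\prod_{g\in G/G_{J_1}}(X-gu_j)$
lie in $F\cap\cL(\hat M)$, and they include a transcendence basis
$x_1,\dots,x_r$. So $H\le\hat M$, and Lemma \ref{L:average} finishes
the proof.
\end{proof}

We fix this basis. The derivations $\partial_i=\partial/\partial x_i$
of $L$ commute with $G$. Next we enlarge $H$ to a divisor which also
bounds the poles of derivatives.

\begin{Proposition}\label{P:P}
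There are an integer $a=a(r)\ge1$, a $G$-invariant nef divisor
$P\ge H$, and $G$-stable $C$-spaces
$\cR_0\subseteq\cR_1\subseteq\dots$ in $L$ with the following
properties.
\begin{itemize}
\item[(a)] $\lambda_{G_J}(P)<n^a$ whenever $\abs J\ge a$.
\item[(b)] $\cR_j\subseteq\cL(jP)$, and $x_i\cR_j$ and
$\partial_i\cR_j$ lie in $\cR_{j+1}$.
\item[(c)] The union of the $\cR_j$ spans $L$ over $F$.
\end{itemize}
\end{Proposition}

\begin{proof}
Let $J$ be as in Lemma \ref{L:start}, and let $L_1$ be the fixed field
of the stabilizer of a point of $J$. Choose a smooth projective model
$Y$ of $L_1$ on which $(1:x_1:\dots:x_r)$ is a morphism to
$\mathbb P^r$. Let $R\ge0$ be the Jacobian divisor of this morphism,
and $Q=2R+2H$. The form $dx_1\wedge\dots\wedge dx_r$ has divisor
$R-(r+1)H$ on $Y$. Therefore $\lambda_{G_J}(R-(r+1)H)\le r$, and
\[
\lambda_{G_J}(Q)\le2r+2(r+2)n^{a_0}.
\]

Set $V_j=H^0(Y,jQ)\subseteq L_1$, so $x_i\in V_1$. The vector field
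$\partial_i$ is regular on $\mathbb P^r$, so by Cramer's rule its poles
on $Y$ are bounded by $R$. For $u\in V_j$ the poles of $du$ are bounded
by $jQ+R+H$. Hence $\partial_iV_j\subseteq V_{j+1}$.

We have $Q\sim2(K_Y+\frac12\Gamma)$ for a smooth member $\Gamma$ of
$\abs{2(r+2)H}$. The canonical ring of a projective klt pair is
finitely generated \cite[Corollary 1.1.2]{BCHM}. So there is $m\ge1$
such that each $V_{jm}$ is spanned by products of $j$ elements of
$V_m$. Define $N$ by letting $mN$ be the pole divisor of a basis of
$V_m$. Then $N$ is nef and fixed by $G_J$, and $H\le N\le Q$. Taking
$m$-th powers shows that $V_j\subseteq\cL(jN)$.

Let $P=\hat N$. Part (a) follows from Lemma \ref{L:average} and Lemma
\ref{L:lambda}(b), because $G$ is transitive on the sets of any given
size. Let $\cR_j$ be spanned by the products $\prod_\nu g_\nu u_\nu$
with $g_\nu\in G$, $u_\nu\in V_{j_\nu}$ and $\sum j_\nu\le j$. Then (b)
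follows from the Leibniz rule. The union of the $V_j$ contains the
integral closure of $C[x_1,\dots,x_r]$ in $L_1$, so it spans $L_1$ over
$F$. The conjugates of $L_1$ generate $L$, and we get (c).
\end{proof}

We abbreviate $\lambda(U)=\lambda_U(P)$. This number depends only on
the conjugacy class of $U$. If it is finite, then $L^U$ is of general
type by Lemma \ref{L:lambda}(d).

\section{Auxiliary Functions}\label{S:aux}

\subsection{Construction}

Consider the Taylor expansion
\[
L\otimes_CL\to L[[T_1,\dots,T_r]],\qquad
u\otimes v\mapsto u\sum_\beta\frac{\partial^\beta v}{\beta!}T^\beta.
\]
This is the completion of the noetherian domain $L\otimes_CL$ at the
kernel $\mathfrak m$ of the multiplication map. For $\Phi\ne0$, let
$\ord\Phi$ be the order $\mu$ of this series. Its part of degree $\mu$,
with $T_i$ replaced by $dx_i$, is the class of $\Phi$ in
\[
\mathfrak m^\mu/\mathfrak m^{\mu+1}=\Sym^\mu\Omega\subseteq
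\Omega^{\otimes\mu}.
\]
We call this tensor the \emph{leading form} of $\Phi$. The order and
the leading form can be computed with any transcendence basis of $L$ in
place of the $x_i$. For $g\in G$ set
\[
\mu_\Phi(g)=\ord\,(1\otimes g)\Phi.
\]
Geometrically, $\Phi$ is a function on the square of a model of $L$,
and $\mu_\Phi$ records its multiplicities along the graphs of the
elements of $G$.

\begin{Lemma}\label{L:Siegel}
Let $\theta\ge3$ be an integer, and $S\subseteq\Sigma\subseteq G$ with
$\Sigma\ne\emptyset$ and $(2\theta)^{2r}\abs S\le\abs\Sigma$. For every
large and sufficiently divisible $s$, there is a nonzero
$\Phi\in\cL(sP)\otimes\cL(2sP)$ such that
\begin{itemize}
\item[(a)] $\mu_\Phi(g)\ge\theta s$ for all $g\in S$, and
\item[(b)] $\mu_\Phi(g)\le s$ for some $g\in\Sigma$.
\end{itemize}
\end{Lemma}

\begin{proof}
By Proposition \ref{P:P}(c) and the linear independence of
automorphisms, some $\cR_{s_0}$ contains elements
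$v_1,\dots,v_{\abs\Sigma}$ such that the matrix
$(gv_j)_{g\in\Sigma,\,j}$ is invertible. For $s\ge s_0$ put
\[
\Phi=\sum_j\sum_{\abs\alpha\le s}u_{j\alpha}\otimes x^\alpha v_j,
\qquad u_{j\alpha}\in\cL(sP).
\]
Condition (a) means that
$\sum u_{j\alpha}\,\partial^\beta(x^\alpha gv_j)=0$ for $g\in S$ and
$\abs\beta<\theta s$. By Proposition \ref{P:P}(b), these sums lie in
$\cL((\theta+3)sP)$. So we have a homogeneous linear system over $C$
with
\[
\abs\Sigma\binom{s+r}{r}\dim\cL(sP)
\]
unknowns, and at most
\[
\abs S\binom{\theta s+r}{r}\dim\cL((\theta+3)sP)
\]
equations. Since $P$ is nef and big, $\dim\cL(sP)\sim s^rP^r/r!$. The
second number divided by the first therefore tends to
$\theta^r(\theta+3)^r\abs S/\abs\Sigma<1$. Thus there is a nontrivial
solution if $s$ is large.

The expansion of $(1\otimes g)\Phi$ is $\sum_jq_j(T)\,e_{gj}(T)$, where
$q_j=\sum_\alpha u_{j\alpha}(x+T)^\alpha$, and $e_{gj}$ is the
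expansion of $1\otimes gv_j$. The matrix $(e_{gj})$ is invertible over
$L[[T]]$. If all these expansions had order greater than $s$, then so
would all $q_j$. But the $q_j$ are polynomials of degree at most $s$,
not all zero. This proves $\Phi\ne0$ and (b).
\end{proof}

\subsection{Inertia groups}

The graphs of the elements of an inertia group meet the diagonal. So if
a function vanishes to higher order along these graphs than along the
diagonal, its leading form has a zero. The next lemma makes this
precise. It holds for all valuations, which is why singularities will
need no separate treatment.

\begin{Lemma}\label{L:inertia}
Let $I$ be the inertia group of $w$ in $U\le G$. Let
$\Psi=\sum_iu_i\otimes v_i\ne0$, where $w(u_i)\ge-b_1$ and
$w(v_i)\ge-b_2$ with integers $b_1,b_2$. Then the leading form $\xi$ of
$\Psi$ satisfies
\[
\ord_w^U\xi\ge\sum_{h\in I}\bigl(\mu_\Psi(h)-\mu_\Psi(1)\bigr)-b_1-b_2.
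\]
\end{Lemma}

\begin{proof}
Write $\mu=\mu_\Psi$ and $e=\abs I$. Let $y_1,\dots,y_r$ be local
coordinates for $(w,U)$. In this proof $\partial_j$ means
$\partial/\partial y_j$; these derivations commute with $U$.

Let $K$ be an algebraic closure of $C(y_2,\dots,y_r)$. Puiseux
expansion at $w$ embeds $L$ into $K((z))$, with $y_1=z^e$ and
$w=\ord_z$, and it maps $L^U$ into $K((y_1))$. The substitutions
$z\mapsto\varepsilon z$ with $\varepsilon^e=1$ induce the $e$ elements
of $I$. Let $\varepsilon_h$ belong to $h$. For $j\ge2$ the derivation
$\partial_j$ acts on the coefficients of a series, so it does not
decrease $w$. Furthermore, $z\,d/dz=ey_1\partial_1$.

Fix $\beta=(\beta_1,\beta')$ with $\abs\beta=\mu(1)$, where $\beta'$
refers to $y_2,\dots,y_r$. We have to bound the value of $w$ on
$c_\beta=\sum_iu_i\partial^\beta v_i$. Define Laurent polynomials
$p_j(Z)$ over $K$ by
\[
\sum_iu_i(z)\,(\partial^{\beta'}v_i)(zZ)=\sum_jp_j(Z)z^j.
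\]
The exponents of $Z$ in $p_j$ lie between $-b_2$ and $j+b_1$. So if
$p_j\ne0$, it has at most $j+b_1+b_2$ nonzero roots, counted with
multiplicity.

Apply $(Z\,d/dZ)^\nu$ and set $Z=\varepsilon_h$. The left hand side
becomes
\[
\sum_iu_i\,(ey_1\partial_1)^\nu\partial^{\beta'}(hv_i),
\]
which is zero for $\nu<\mu(h)-\abs{\beta'}$. So each $p_j$ vanishes at
$\varepsilon_h$ to order at least $\mu(h)-\abs{\beta'}$. Therefore
$p_j=0$ unless
\[
j\ge j_0:=\sum_{h\in I}(\mu(h)-\abs{\beta'})-b_1-b_2.
\]
Now take $h=1$ and $\nu=\beta_1$. The terms with derivatives of total
order less than $\mu(1)$ vanish, so the left hand side equals
$(ey_1)^{\beta_1}c_\beta$. Thus $w(c_\beta)\ge j_0-e\beta_1$. As
$\beta_1+\abs{\beta'}=\mu(1)$, this is the asserted bound.
\end{proof}

\subsection{A group theoretic criterion}

Let $U$ act transitively on a finite set $O$. For $h\in U$ and
$i,j\in O$, let $p_h(i,j)$ be the proportion of those $u\in U$ for
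which $h^u=u^{-1}hu$ maps $i$ to $j$. Then $\sigma_h=1-p_h(i,i)$ is the
proportion of the points moved by $h$.

\begin{Definition}
The action is \emph{$\gamma$-spread} if $p_h(i,j)\le\gamma\sigma_h$ for
all $h\in U$ and all $i\ne j$.
\end{Definition}

By the \emph{subdegrees} we mean the orbit lengths of the stabilizer of
$i$ on $O\setminus\{i\}$. The function $j\mapsto p_h(i,j)$ is constant
on these orbits, and its sum over all $j\ne i$ is $\sigma_h$. So if all
subdegrees are at least $\nu$, the action is $1/\nu$-spread.

In the following criterion, $d$ should be thought of as the distance to
a very small subset of $\Sigma$. Condition (ii) will imply that a
suitable conjugate of $U$ moves a given element closer to this subset,
on average.

\begin{Proposition}\label{P:crit}
Let $U\le\Sigma\le G$. Suppose that $U$ has a transitive
$\gamma$-spread action on a set $O$ with $\abs O\le n$, whose kernel
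$U_0$ satisfies $\lambda(U_0)<n^b$ for an integer $b\ge1$. Let
$d:\Sigma\to\{0,1,\dots,n\}$ have the following properties.
\begin{itemize}
\item[(i)] $d$ has at most $n^{-2r(b+3)}\abs\Sigma$ zeros.
\item[(ii)] For each $g\in\Sigma$ there are $\tau\in\Sigma$ and
$J,B\subseteq O$ with $\gamma\abs J\abs B\le1/2$, such that
\[
d(\tau h\tau^{-1}g)\le\abs{hJ\cap B}\quad\text{for all }h\in U,
\]
with equality for $h=1$.
\end{itemize}
Then $\lambda(U)<n^{b+3}$. In particular, $L^U$ is of general type.
\end{Proposition}

\begin{proof}
Set $\theta=9n^{b+2}$, so $2\theta\le n^{b+3}$. Let $s$ be large and
sufficiently divisible. Let $\Phi$ be given by Lemma \ref{L:Siegel},
with $S$ the set of zeros of $d$, and write $\mu=\mu_\Phi$. The
assumption on $U_0$ gives a tensor $\omega$ of weight $m\le4n^bs$ with
$\ord_w^{U_0}\omega\ge4s\,w(P)$ for all $w$.

Put $\kappa=8n^{b+1}s$, and choose $g\in\Sigma$ such that
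$\mu(g)+\kappa d(g)$ is minimal. By Lemma \ref{L:Siegel}(b), the
minimum is at most $s+\kappa n<\theta s$. So $\mu(g)<\theta s$, and
hence $d(g)\ge1$. Take $\tau,J,B$ as in (ii). We replace $U$ by
$\tau U\tau^{-1}$ and transport the action on $O$, so we may assume
$\tau=1$. By minimality,
\begin{equation}\label{E:min}
\mu(hg)-\mu(g)\ge\kappa\bigl(d(g)-d(hg)\bigr)\quad\text{for }h\in U.
\end{equation}
Since $\abs{J\cap B}=d(g)\ge1$, we also have
\begin{equation}\label{E:drift}
\begin{split}
\frac1{\abs U}\sum_{u\in U}d(h^ug)
&\le\sum_{i\in J,\,j\in B}p_h(i,j)\\
&\le(1-\sigma_h)d(g)+\gamma\sigma_h\abs J\abs B
\le d(g)-\frac{\sigma_h}2.
\end{split}
\end{equation}
Define a function on $U$ by
\[
\phi(h)=\begin{cases}
\mu(hg)-\mu(g)&\text{if }h\in U_0,\\
\mu(hg)-\mu(g)-m&\text{if }h\notin U_0.
\end{cases}
\]
For $h\notin U_0$ we have $\sigma_h\ge1/n$, so $\kappa\sigma_h/2\ge m$.
As $U_0$ is normal in $U$, \eqref{E:min} and \eqref{E:drift} yield
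\begin{equation}\label{E:class}
\sum_{u\in U}\phi(h^u)\ge0\quad\text{for every }h\in U.
\end{equation}

Let $\xi$ be the leading form of $(1\otimes g)\Phi$, and
$\zeta=\xi\otimes\omega$. The weight of $\zeta$ is
$\mu(g)+m<n^{b+3}s$. Let $I_w$ be the inertia group of $w$ in $U$.
Lemma \ref{L:inertia} for $\xi$, with $b_1+b_2=3s\,w(P)$, and Lemma
\ref{L:lambda}(c) for $\omega$ give
\[
\ord_w^U\zeta\ge s\,w(P)+\sum_{h\in I_w}\phi(h)
\]
for all $w$. For $u\in U$ we have
$\ord_w^U(u\zeta)=\ord_{w\circ u}^U\zeta$ and
$I_{w\circ u}=u^{-1}I_wu$. Since $P$ is $G$-invariant, \eqref{E:class}
shows that
\[
\ord_w^U\bigotimes_{u\in U}u\zeta\ge\abs U\,s\,w(P)
\]
for all $w$. This tensor has weight less than $n^{b+3}\abs Us$, so
$\lambda(U)<n^{b+3}$.
\end{proof}

\section{Applications}\label{S:app}

With $a$ from Proposition \ref{P:P}, set
\[
a'=2r(a+3),\qquad c_1=8a'^2+1.
\]

\subsection{Intransitive groups and factorizations}

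\begin{Theorem}\label{T:sets}
If $U\le G$ stabilizes a set of size $m$ with $c_1\le m\le n/2$, then
$\lambda(U)<n^{a+3}$, and $L^U$ is of general type.
\end{Theorem}

\begin{Corollary}\label{C:factor}
For each $r$ there is a constant $c$ with the following property. Let
$k$ have characteristic $0$, and let $f\in k(t_1,\dots,t_r)[X]$ have
degree $n$ and Galois group $\alt_n$ or $\sym_n$.
\begin{itemize}
\item[(a)] If $g_1,\dots,g_r\in k(z)$ are algebraically independent,
then $f(g(z),X)$ has an irreducible factor of degree at least $n-c$
over $k(z)$.
\item[(b)] If $k$ is a number field and {\rm(BL)} holds, then
$f(\bar t,X)$ has an irreducible factor of degree at least $n-c$ for
all $\bar t\in k^r$ outside a proper Zariski closed set.
\end{itemize}
\end{Corollary}

\begin{Remark*}
One cannot take $c<r$. For $n\ge r+2$ consider
\[
f=X^n-X+t_1+t_2X+\dots+t_rX^{r-1}.
\]
Its group is $\sym_n$, as this is so for $X^n-X+t_1$. By Lagrange
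interpolation, any $r$ distinct elements $z_1,\dots,z_r\in k$ are roots
of $f(\bar t,X)$ for a unique $\bar t\in k^r$. The map $z\mapsto\bar t$
has finite fibers, so it is dominant. Hence $f(\bar t,X)$ has $r$
linear factors for a dense set of $\bar t$.
\end{Remark*}

\begin{proof}[Proof of Theorem \ref{T:sets}]
We may assume that $U$ is the full stabilizer of a set $O$ of size $m$.
It is doubly transitive on $O$, so this action is $\gamma$-spread with
$\gamma=1/(m-1)$. The kernel $G_O$ satisfies $\lambda(G_O)<n^a$, since
$m\ge a$.

Set $\ell=2a'$ if $m\le\sqrt n$, and $\ell=\lceil a'\log_2n\rceil$
otherwise. In both cases
\[
(m/n)^\ell\le n^{-a'}\quad\text{and}\quad\gamma\ell^2\le1/2.
\]
Fix sets $J_0$ of size $\ell$ and $O_0$ of size $m-\ell$, and put
\[
d(g)=\abs{gJ_0\setminus O_0}\quad\text{for }g\in\Sigma=G.
\]
The proportion of zeros of $d$ is at most $(m/n)^\ell$. This is
condition (i) of Proposition \ref{P:crit}, with $b=a$.

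Given $g$, choose $\tau\in G$ with $\tau O\supseteq O_0\cup gJ_0$. The
subsets $J=\tau^{-1}gJ_0$ and $B=O\setminus\tau^{-1}O_0$ of $O$ both
have size $\ell$. For $h\in U$ we get
\[
d(\tau h\tau^{-1}g)=\abs{hJ\setminus\tau^{-1}O_0}=\abs{hJ\cap B},
\]
so (ii) holds as well.
\end{proof}

Suppose that $L^U$ is not of general type. By the theorem, each
$U$-invariant set has size less than $c_1$ or greater than $n-c_1$. If
all orbits were of the first kind, then some union of them would have
size between $c_1$ and $2c_1$. Therefore
\begin{equation}\label{E:orbit}
U\text{ has an orbit }\Delta\text{ with }\abs\Delta>n-c_1.
\end{equation}

\begin{proof}[Proof of Corollary \ref{C:factor}]
Choose $c$ larger than $c_1$, and larger than the lower bounds we
imposed on $n$, for all transcendence degrees up to $r$. For $n\le c$
there is nothing to prove. Otherwise, by Section \ref{SS:min}, each
admissible group satisfies \eqref{E:orbit}. Apply Proposition
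\ref{P:Hset} and the paragraph following it.
\end{proof}

\subsection{Imprimitive groups with small blocks}

The explicit bound in Theorem \ref{T:sets} allows us to apply the
criterion a second time.

\begin{Proposition}\label{P:blocks}
Let $\abs\Delta>n-c_1$, and let $O$ be a partition of $\Delta$ into
blocks of size $q$, where $2\le q\le n^{1/4}$. If $U$ is the stabilizer
of this partition in $G$, then $L^U$ is of general type.
\end{Proposition}

\begin{proof}
The action of $U$ on $O$ is doubly transitive, hence $\gamma$-spread
with $\gamma=1/(\abs O-1)\le2q/n$. Its kernel $U_0$ stabilizes a union
of $c_1$ blocks, so $\lambda(U_0)<n^b$ with $b=a+3$ by Theorem
\ref{T:sets}.

Let $\Sigma$ be the stabilizer of $\Delta$ in $G$, and $\ell=4r(b+3)$.
Fix distinct blocks $\pi_1,\dots,\pi_\ell\in O$, and let $d(g)$ be the
number of $i$ with $g\pi_i\notin O$. Pick two points in each $\pi_i$,
and choose their images under a random $g\in\Sigma$ one pair after the
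other. Each pair lands in a single block with conditional probability
at most $q/(\abs\Delta-2\ell)\le n^{-1/2}$. This gives (i).

Given $g$, the sets $g\pi_i$ meet at most $q\ell$ blocks. Partition the
union of these blocks anew into $q$-sets, in such a way that the
$g\pi_i$ are among them, and keep the other blocks. The resulting
partition is $\tau O$ for some $\tau\in\Sigma$. Put
\[
J=\{\tau^{-1}g\pi_1,\dots,\tau^{-1}g\pi_\ell\},\qquad
B=\{\pi\in O\mid\tau\pi\notin O\}.
\]
Then $d(\tau h\tau^{-1}g)=\abs{hJ\cap B}$ for $h\in U$, and
$\gamma\abs J\abs B\le2q^2\ell^2/n\le1/2$. So (ii) holds, and
Proposition \ref{P:crit} applies.
\end{proof}

\section{Using the Simple Groups Classification}\label{S:class}

To pass from factorizations to Galois groups we quote two consequences
of the classification. A finite $6$-transitive group is alternating or
symmetric \cite[\S7.3]{DM}. And in a finite primitive group with a
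subdegree $\nu$, the order of a point stabilizer is bounded in terms of
$\nu$. The latter is Sims' conjecture, proved in \cite{CPSS}.

The assumptions of Section \ref{SS:min} are still in force. We write
$\alt(\Delta)$ for the group of even permutations which move only
points of $\Delta$.

\begin{Theorem}\label{T:main}
For each $U\le G$, one of the following holds.
\begin{itemize}
\item[(a)] $L^U$ is of general type, or
\item[(b)] $U$ has an orbit $\Delta$ with $\abs\Delta>n-c_1$ and
$\alt(\Delta)\le U$.
\end{itemize}
\end{Theorem}

\begin{proof}
Suppose that both fail. Let $\Delta$ be the orbit from \eqref{E:orbit},
$\Sigma$ its stabilizer in $G$, and $\bar U$ the group induced by $U$
on $\Delta$. The elements of $U$ which fix all points outside $\Delta$
induce a normal subgroup of $\bar U$ of index at most $c_1!$. If
$\bar U$ contained $\alt(\Delta)$, then so would this subgroup, and (b)
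would hold. So $\bar U$ does not contain $\alt(\Delta)$.

Finite extensions of fields of general type are of general type. So we
may enlarge $U$ to a subgroup of $\Sigma$ which is maximal subject to
$\alt(\Delta)\not\le\bar U$. We obtain a contradiction by showing that
$L^U$ is of general type for this larger group.

We use Proposition \ref{P:crit} with $O=\Delta$. The kernel lies in
$G_\Delta$, so we can take $b=a$. Let $\nu$ be the least subdegree of
$\bar U$. All tuples below have distinct entries from $\Delta$.

\emph{A small invariant set of tuples.} If $\nu\le n^{1/4}$, take an
orbit of $U$ on pairs which belongs to the subdegree $\nu$. Let $\cT$
consist of the tuples which are concatenations of $2a'$ pairs from this
orbit. If $\nu>n^{1/4}$, take an orbit on $6$-tuples which contains at
most half of them, and let $\cT$ consist of the concatenations of
$\lceil3a'\log_2n\rceil$ of its members. The length $\ell$ of the
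tuples in $\cT$ is $4a'$ in the first case, and $O(\log n)$ in the
second.

The set $\cT$ is $U$-invariant. It is nonempty, because by transitivity
a set of at most $6$ points has a $U$-translate which avoids any given
set of fewer than $\abs\Delta/6$ points. Choose a random $\ell$-tuple
piece by piece. Each piece lies in the chosen orbit with conditional
probability at most $n^{-1/2}$ in the first case, and at most $3/4$ in
the second. So $\cT$ contains a proportion at most $n^{-a'}$ of all
$\ell$-tuples.

\emph{The function $d$.} Fix an $\ell$-tuple $\mathbf j$. For
$g\in\Sigma$, let $d(g)$ be the least number of positions in which
$g\mathbf j$ differs from a member of $\cT$. As $\Sigma$ is transitive
on $\ell$-tuples, (i) holds.

Given $g$, let $\mathbf i\in\cT$ attain this minimum, and let $J$ be
the set of its entries. Choose $\tau\in\alt(\Delta)$ with
$\tau\mathbf i=g\mathbf j$, such that the set $B$ of points moved by
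$\tau$ has size at most $2\ell+2$. For $h\in U$, the tuple
$\tau h\tau^{-1}g\mathbf j=\tau h\mathbf i$ differs from
$h\mathbf i\in\cT$ in exactly $\abs{hJ\cap B}$ positions. Since
$\abs J\abs B\le4\ell^2$, condition (ii) holds provided that the action
on $\Delta$ is $1/(8\ell^2)$-spread.

So we are done if $\nu\ge8\ell^2$, and this includes the case
$\nu>n^{1/4}$. From now on $\ell=4a'$, and $\nu$ is bounded.

\emph{The imprimitive case.} By maximality, $U$ is the stabilizer of a
partition of $\Delta$ into blocks of some size $q$, with
$2\le q\le\abs\Delta/2$. Then $\bar U$ has index at most $2$ in a
wreath product with subdegrees $q-1$ and $\abs\Delta-q$. Hence
$q\le2\nu+1$, and Proposition \ref{P:blocks} applies.

\emph{The primitive case.} By Sims' conjecture, a point stabilizer of
$\bar U$ has bounded order $c_2$. Suppose that some $h\ne1$ in $\bar U$
has fewer than $16\ell^2c_2$ conjugates. They generate a normal
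subgroup $M$ whose centralizer has bounded index. As $M$ is transitive,
$\abs M\ge\abs\Delta$, so $M$ has a nontrivial center. Thus $\bar U$
has a nontrivial abelian normal subgroup, and so it lies in a full
affine group on $\Delta$. By maximality it has index at most $2$ in
this doubly transitive group. Then $\nu\ge(\abs\Delta-1)/2$, which is
false for large $n$.

So each $h\ne1$ has at least $16\ell^2c_2$ conjugates. At most $c_2$ of
them map a given $i$ to a given $j$. Therefore
$p_h(i,j)\le1/(16\ell^2)$ for all $i$ and $j$, and in particular
$\sigma_h\ge1/2$. The action is $1/(8\ell^2)$-spread, as required.
\end{proof}

As in the proof of Corollary \ref{C:factor}, Proposition \ref{P:Hset}
now gives the following. Here the degree of $f$ is arbitrary.

\begin{Corollary}\label{C:main}
For each $r$ there is a constant $c$ with the following property. Let
$k$ have characteristic $0$, and let $f\in k(t_1,\dots,t_r)[X]$ be
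separable with Galois group isomorphic to $\alt_n$ or $\sym_n$, where
$n>c$.
\begin{itemize}
\item[(a)] If $g_1,\dots,g_r\in k(z)$ are algebraically independent,
then the group $\Gal(f(g(z),X)/k(z))$ contains a conjugate of
$\alt_{n-c}$.
\item[(b)] If $k$ is a number field and {\rm(BL)} holds, then
$\Gal(f(\bar t,X)/k)$ contains a conjugate of $\alt_{n-c}$ for all
$\bar t\in k^r$ outside a proper Zariski closed set.
\end{itemize}
\end{Corollary}

Part (b) uses (BL) only in dimensions up to $r$. Our last consequence
concerns monodromy groups.

\begin{Corollary}
For each $r$ there is a constant $c$ with the following property. Let
$Y\dashrightarrow Z$ be a dominant rational map between complex
varieties of dimension $r$, with monodromy group isomorphic to $\alt_n$
or $\sym_n$, where $n>c$. Suppose that $Z$ is rationally connected, and
that $Y$ dominates no positive dimensional variety of general type.
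Then the degree of the map is at most $2n^c$. If the monodromy action
is primitive, then it is the action on $m$-sets for some $m\le c$.
\end{Corollary}

\begin{proof}
Let $U$ be a point stabilizer of the monodromy action. By Section
\ref{SS:min} and Theorem \ref{T:main}, $U$ has an orbit $\Delta$ on
$\{1,\dots,n\}$ with $\abs\Delta\ge n-c$ and $\alt(\Delta)\le U$. This
bounds the index of $U$. The monodromy action is faithful, so
$\abs\Delta<n$. If $U$ is maximal, it is therefore the stabilizer of
the complement of $\Delta$.
\end{proof}

\begin{Remark*}
The assumption on $Y$ holds for rationally connected varieties and for
abelian varieties. Our constant $c_1$ grows exponentially with $r$,
because of Lemma \ref{L:start}. For $r=1$ and large $n$, the sharp
value in Corollary \ref{C:main} is $2$ by \cite{MN}, and our argument
does not recover it.
\end{Remark*}

\begin{Question}
For $n$ large in terms of $r$, can $\alt_{n-c}$ in Corollary
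\ref{C:main} be replaced by $\alt_{n-2r}$?
\end{Question}

\end{document}
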